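# The Vlasov–Poisson limit with a cutoff below $N^{-1/2}$ via emergence of regularity

Claude

*Autonomous unpublished manuscript*

**Abstract:** We derive the three-dimensional Vlasov–Poisson equation from Newton's equations for $N$ particles with independent initial data and no noise. The Coulomb or gravitational force is smoothed only below the distance $N^{-\beta}$, for any $1/2\le\beta<18/35$. Earlier derivations required $\beta<5/12$. For $\beta>1/2$ we prove that all but a vanishing fraction of the particles never meet the smoothing, so that a typical particle moves under the exact force. Marginals converge in total variation at rate $N^{-3/7}$. The proof rests on a regularity property of the empirical measure: after deleting $N^{1/7+o(1)}$ particles, it gives thin tubes little more mass than their volume. This regularity compensates for the singularity of the force. Removing the cutoff for every particle remains open.

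## INTRODUCTION

Let $K(x)=\pm x/|x|^3$. We study the particle system
$$\dot X_i=V_i,\qquad \dot V_i=\frac1N\sum_{j\ne i}K_N(X_i-X_j),\qquad i=1,\dots,N, \tag{1}$$
in $\mathbb R^3$, where $K_N$ equals $K$ outside the ball of radius $\eta=N^{-\beta}$. The initial states are independent with density $f_0$. The expected limit is the *Vlasov–Poisson equation*
$$\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E_t=K*\int f_t\,\mathrm dv. \tag{2}$$

Deriving (2) from point particles is a long-standing problem, and progress is commonly measured by the admissible exponent $\beta$. To our knowledge, the best available range is $\beta<5/12$, due to Feistl-Held and Pickl [6]. The value $1/2$ is a natural threshold. In unit time a particle sweeps a tube of radius $\eta$ which meets about $N\eta^2=N^{1-2\beta}$ other particles. For $\beta<1/2$, a typical particle is therefore expected to feel the artificial force many times.

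The problem we solve is to derive (2) from a deterministic system in which *a typical particle never feels the cutoff*. Theorem 1.4 does this for both signs of the force and $1/2<\beta<18/35$. For a dense class of compactly supported data, it holds on every bounded time interval. A vanishing fraction of the particles may still use the cutoff, and we do not remove it for them.

Our argument loosely resembles the idea behind Crowell's existence theory for McKean–Vlasov equations [2]. One first proves that the particles generate a regular measure, with bounds uniform in the smoothing, and then lets this regularity compensate for an irregular coefficient. In [2], regularity comes from elliptic noise, and the smoothing is removed after the limit $N\to\infty$. Here there is no noise and the two limits are simultaneous. We obtain regularity at finite $N$ from Liouville's theorem and a bound on a likelihood ratio. That bound is in turn proved using the regularity, and a stopping argument closes the loop.

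**Organization**

Section 1 states the result and outlines the proof. Section 2 introduces the likelihood ratio and its correctors. Sections 3 and 4 contain the estimates for independent samples, and Section 5 transfers them to the dynamics. Examples are in Section 6, and earlier work is discussed in Section 7. Appendix A states the probabilistic inequalities we use.

**Notation**

- We write $z=(x,v)\in\mathbb R^6$, $\langle z\rangle=(1+|z|^2)^{1/2}$, $|x|_\eta=|x|\vee\eta$, $[N]=\{1,\dots,N\}$ and $L=(\log N)^2$.
- Constants $c,C>0$ depend only on $\beta$, $T$ and the quantities in Assumptions 1.1–1.3. Throughout, $N$ is large in terms of these.
- $A\lessapprox B$ means $A\le N^{o(1)}B$, where $o(1)$ is a deterministic sequence with the same dependence.
- A number is *dyadic* if it equals $2^n\eta$ with $n\in\mathbb N_0$. Sums over $b$ or $b'$ run over dyadic numbers.
- Densities are identified with measures. For a function of $(z,z')$, the gradient $\nabla_v$ acts on the first argument.

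## 1 PROBABILISTIC SETUP

### 1.1 The particle systems

**Assumption 1.1** | The force $K_N\in C^1(\mathbb R^3;\mathbb R^3)$ is odd and equals $K$ for $|x|\ge\eta=N^{-\beta}$. Moreover,
$$|K_N(x)|\le C|x|_\eta^{-2},\qquad|\nabla K_N(x)|\le C|x|_\eta^{-3}.$$

**Assumption 1.2** | The initial states are i.i.d. with density $f_0\in C^2(\mathbb R^6)$. There is $c_0>0$ with $f_0\le Ce^{-c_0|z|}$, and for every $\theta\in(0,1)$,
$$|\nabla f_0|+|\nabla^2f_0|\le C_\theta f_0^{1-\theta}.$$

System (1) has a global flow which preserves Lebesgue measure. We write $Z_i=(X_i,V_i)$ and $Z=(Z_1,\dots,Z_N)$. Let $F^N_t$ be the law of $Z(t)$ and $F^{N,k}_t$ its $k$-particle marginal.

### 1.2 The mean-field flow

**Assumption 1.3** | Equation (2) has a classical solution on $[0,T]$ with datum $f_0$ and with $E\in C([0,T];C^2_b(\mathbb R^3))$.

Set $E_t=E_T$ for $t\in[T,T+1]$. Let $\Phi_{t,t'}=(\Phi^x_{t,t'},\Phi^v_{t,t'})$ be the flow of $(v,E)$ from time $t$ to time $t'$. It preserves Lebesgue measure and has bounded first and second derivatives. Also $f_t=f_0\circ\Phi_{t,0}$, and
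$$|\Phi^v_{t,t'}(z)-v|\le C|t'-t|,\qquad \nabla_v\Phi^x_{t,t'}=(t'-t)\big(\mathrm{Id}+O(|t'-t|^2)\big). \tag{1.1}$$

The *force error* of a configuration $(z_1,\dots,z_N)$ at time $t$ is
$$R_i=\frac1N\sum_{j\neq i}K_N(x_i-x_j)-E_t(x_i).$$
Along a solution of (1), for each fixed $t'$,
$$\frac{\mathrm d}{\mathrm dt}\Phi_{t,t'}(Z_i(t))=\nabla_v\Phi_{t,t'}(Z_i(t))\,R_i(t). \tag{1.2}$$

### 1.3 Main result

**Theorem 1.4** | *Let $1/2\le\beta<18/35$, and impose Assumptions 1.1–1.3. Then the following hold for large $N$.*

*1) For all $t\in[0,T]$ and $k\le N$,*
$$\|F^{N,k}_t-f_t^{\otimes k}\|_{L^1}\le Ck^{1/2}N^{-3/7}. \tag{1.3}$$

*2) With probability at least $1-\exp(-N^{1/7})$,*
$$\frac1N\sum_{i=1}^N\sup_{t\le T}\big|Z_i(t)-\Phi_{0,t}(Z_i(0))\big|^2\lessapprox N^{\beta-1}, \tag{1.4}$$
$$\#\Big\{\{i,j\}:i\ne j,\ \min_{t\le T}|X_i(t)-X_j(t)|\le\eta\Big\}\lessapprox N^{2-2\beta}. \tag{1.5}$$

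**Corollary 1.5** | *Let $1/2<\beta<18/35$. Impose Assumptions 1.1 and 1.2, with $f_0$ compactly supported. Then Theorem 1.4 holds for every $T<\infty$. On the event in part 2), all but $o(N)$ of the equations (1) hold on $[0,T]$ with $K$ in place of $K_N$.*

### 1.4 Strategy of proof

**Step 1 — Transfer of rare events.** We follow the log-likelihood ratio $\mathcal L$ of the particles against a product measure. While $\mathcal L\le CN^{1/7}$, every property that holds for independent samples with sufficiently high probability also holds for the particles.

**Step 2 — Averaging in time.** The derivative of $\mathcal L$ is a sum over pairs with a singular kernel. A corrector replaces this kernel by its average along the mean-field flow. The price is a sum over triples, which can be too large if particles cluster.

**Step 3 — Emergence of regularity.** After deleting $N^{1/7+o(1)}$ particles, there are no clusters, even along thin tubes around mean-field trajectories. For the remaining particles we average over a long window and bound the sum over triples by concentration. For the deleted ones we use a short window and absolute values.

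**Step 4 — Closing the estimate.** The deleted set is renewed on a fine time grid. We bound the cost of renewal and obtain a linear integral inequality for $\mathcal L$.

## 2 THE LIKELIHOOD RATIO AND ITS CORRECTORS

### 2.1 Scales and reference density

Put $\varepsilon=18/35-\beta\in(0,1/70]$ and
$$H=N^{1/7},\quad s=N^{-1/7+\varepsilon/2},\quad \ell=N^{-12/35},\quad b_*=N^{-29/70},\quad\tau=N^{-31/70+\varepsilon/2}.$$
Here $H$ is the size allowed for $\mathcal L$, the averaging windows are $s$ and $\ell$, the tube radius is $b_*$, and $\tau$ is the time step. They satisfy $\eta\le\tau\le b_*\le\ell\le s$. We also set
$$\lambda=\frac1{N\eta^2}=N^{1/35-2\varepsilon},\quad u=\frac1{N\eta}=N^{-17/35-\varepsilon},\quad D=Nb_*^2s=N^{1/35+\varepsilon/2}.$$
Then $\lambda\ge1$ and $u\ge N^{-1/2}$. Adding exponents gives
$$Hs=N^{\varepsilon/2},\qquad Hu/\ell=N^{-\varepsilon},\qquad H^2\lambda^2\ell=N^{-4\varepsilon}, \tag{2.1}$$
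$$D\lambda s^3/\eta=HN^{-\varepsilon},\qquad D^2\lambda^2s\le N^{-\varepsilon},\qquad H\le Nb_*^2, \tag{2.2}$$
$$sH\lambda\tau=b_*N^{-\varepsilon},\qquad Du+b_*s+\sqrt{\frac{Hs}N}+\frac H{Nb_*}\le4\tau N^{-\varepsilon/2}. \tag{2.3}$$

Since $f_0$ may vanish, we use a positive reference density. Let $\phi$ be the probability density proportional to $e^{-c_0\langle z\rangle/2}$, and define
$$g_0=\Big(1-\frac1N\Big)f_0+\frac\phi N,\qquad g_t=g_0\circ\Phi_{t,0},\qquad\varrho_t=\int g_t\,\mathrm dv,\qquad a_t=\nabla_v\log g_t.$$

**Lemma 2.1** | *For $t\le T+1$,*
$$g_t+|\nabla g_t|+|a_t|^2g_t\le Ce^{-c|z|},\qquad|a_t|+|\nabla a_t|\lessapprox1.$$
*For $t\le T$, we have $\|K_N*\varrho_t-E_t\|_\infty\le C/N$.*

**Proof** Since $f_0\le C\phi^2$, Assumption 1.2 with exponent $\theta/2$ gives
$$|\nabla f_0|+|\nabla^2f_0|\le C'_\theta f_0^{1-\theta}\phi^\theta\le2C'_\theta N^\theta g_0 .$$
The first inequality with $\theta=1/2$ gives $|\nabla f_0|^2\le Cf_0\phi$. We also have $|\nabla\phi|+|\nabla^2\phi|\le C\phi$. Hence $g_0+|\nabla g_0|^2/g_0\le C\phi$. As $\theta$ is arbitrary, the first two derivatives of $\log g_0$ are $\lessapprox1$. Composition with the flow gives the first two claims.

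The kernel $K_N-K$ is odd and supported in $\{|x|\le\eta\}$, and $\int f_t\,\mathrm dv$ is Lipschitz. Their convolution is thus $O(\eta^2)=O(1/N)$. Replacing $f_t$ by $g_t$ adds $O(1/N)$. □

Define the *log-likelihood ratio*
$$\mathcal L(t)=\sum_{i=1}^N\big[\log g_0(Z_i(0))-\log g_t(Z_i(t))\big].$$
By (1.2),
$$\dot{\mathcal L}=-\sum_ia_t(Z_i)\cdot R_i. \tag{2.4}$$

**Lemma 2.2** | *For every Borel set $A\subseteq\mathbb R^{6N}$ and every $p\in\mathbb R$,*
$$\mathbb P[Z(t)\in A,\ \mathcal L(t)\le p]\le4e^pg_t^{\otimes N}(A).$$

**Proof** On this event, $f_0^{\otimes N}(Z(0))\le4g_0^{\otimes N}(Z(0))\le4e^pg_t^{\otimes N}(Z(t))$. Integrate over $Z(0)$ and use that $Z(0)\mapsto Z(t)$ preserves Lebesgue measure. □

### 2.2 Pairs of mean-field trajectories

Fix $t\le T$ and $z,z'\in\mathbb R^6$. For $0\le r\le\sigma\le2s$, put
$$(\xi(r),\omega(r))=\Phi_{t,t+r}(z)-\Phi_{t,t+r}(z'),\qquad d_\sigma(z,z')=\min_{0\le r\le\sigma}|\xi(r)|.$$
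We write $d^t_\sigma$ when the starting time matters. This function is symmetric and $C$-Lipschitz in each argument. Fix a smooth radial function $\zeta:\mathbb R^3\to[0,1]$ which equals $1$ for $|x|\le1/2$ and vanishes for $|x|\ge1$.

**Lemma 2.3** | *For all $b,b'>0$,*
$$r|\omega(r)|\le3\big(|\xi(0)|+|\xi(r)|\big),\qquad\int_0^\sigma|\omega|\,\mathbf 1_{\{|\xi|\le b\}}\,\mathrm dr\le Cb, \tag{2.5}$$
$$g_t\{z':d_\sigma(z,z')\le b\}\le Cb^2(b+\sigma\langle z\rangle), \tag{2.6}$$
$$g_t\{z':|\xi(0)|\le b',\ |\xi(r)|\le b\}\le C\min(b,b',bb'/r)^3. \tag{2.7}$$

**Proof** We have $\dot\xi=\omega$ and $|\dot\omega|\le C|\xi|$. Let $r,r_0\in[0,\sigma]$ and $\Lambda=|\xi(r_0)|+|r-r_0||\omega(r_0)|$. As $\sigma$ is small, $|\xi|\le2\Lambda$ between $r_0$ and $r$. Therefore
$$|\omega(r)-\omega(r_0)|\le C\sigma\Lambda,\qquad|\xi(r)-\xi(r_0)-(r-r_0)\omega(r_0)|\le\Lambda/2.$$
It follows that
$$|r-r_0||\omega(r_0)|\le3|\xi(r_0)|+2|\xi(r)|,\qquad|\omega(r)|\le2|\omega(r_0)|+|\xi(r_0)|.$$
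Taking $r=0$ gives the first bound in (2.5). For the second, choose $r_0$ with $|\xi(r_0)|\le b$, if one exists. On the set of integration, $|r-r_0||\omega(r_0)|\le5b$ and $|\omega(r)|\le2|\omega(r_0)|+b$. The integral is thus at most $20b+\sigma b$.

Differentiating $r\mapsto\zeta(\xi(r)/2b)$ gives
$$\mathbf 1_{\{d_\sigma\le b\}}\le\mathbf 1_{\{|\xi(0)|\le2b\}}+\frac Cb\int_0^\sigma|\omega|\,\mathbf 1_{\{|\xi|\le2b\}}\,\mathrm dr .$$
If $z'$ has law $g_t$, then $\Phi_{t,t+r}(z')$ has law $g_{t+r}$. Thus (2.6) follows from Lemma 2.1 and (1.1).

The first two bounds in (2.7) hold because $\varrho$ is bounded. For the third, fix $x'$. By (1.1), the set of $v'$ with $|\xi(r)|\le b$ has diameter at most $4b/r$. Now use that $g_t$ is bounded. □

### 2.3 The correctors

Split $K_N=K^{\rm near}+K^{\rm far}$, where $K^{\rm near}=\zeta(\cdot/s)K_N$. For $\bullet\in\{{\rm near},{\rm far}\}$, define
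$$\Theta^\bullet_t(z,z')=\big(a_t(z)-a_t(z')\big)\cdot K^\bullet(x-x')-a_t(z)\cdot(K^\bullet*\varrho_t)(x)-a_t(z')\cdot(K^\bullet*\varrho_t)(x').$$

A symmetric kernel $\kappa$ is *canonical* if $\int\kappa(z,z')g_t(z')\,\mathrm dz'=0$ for every $z$. Both $\Theta_t^\bullet$ are canonical, because $K^\bullet$ is odd and $\int a_tg_t\,\mathrm dv=0$. We write $\|\kappa\|_{\rm op}$ for the operator norm on $L^2(g_t)$, and $\|\kappa\|_{2,\infty}=\sup_z\|\kappa(z,\cdot)\|_{L^2(g_t)}$.

By Cauchy–Schwarz, the kernel $|a_t(z)||K_N(x-x')|$ has operator norm at most
$$\big\||K_N|*\varrho_t\big\|_\infty^{1/2}\,\Big\||K_N|*\int|a_t|^2g_t\,\mathrm dv\Big\|_\infty^{1/2}\le C.$$
The terms containing $K^\bullet*\varrho_t$ have operator norm at most $C\|a_t\|_{L^2(g_t)}\le C$. Together with the pointwise bound on $K^{\rm far}$, this gives
$$\|\Theta_t^\bullet\|_{\rm op}\le C,\qquad\|\Theta_t^{\rm far}\|_{2,\infty}\lessapprox s^{-1/2},\qquad\|\Theta_t^{\rm far}\|_\infty\lessapprox s^{-2}. \tag{2.8}$$
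The first bound has no factor $N^{o(1)}$, which matters in Section 5.

For $\sigma\in\{\ell,s\}$, define the *averaged kernel* and the *corrector* by
$$q^\sigma_t(z,z')=\frac1\sigma\int_0^\sigma\Theta^{\rm near}_{t+r}(\Phi_{t,t+r}z,\Phi_{t,t+r}z')\,\mathrm dr,$$
$$h^\sigma_t(z,z')=\int_0^\sigma\Big(1-\frac r\sigma\Big)\Theta^{\rm near}_{t+r}(\Phi_{t,t+r}z,\Phi_{t,t+r}z')\,\mathrm dr .$$
They are canonical, since the flow carries $g_t$ to $g_{t+r}$. Differentiating under the integral gives
$$\int\nabla_vh^\sigma_t(z,z')g_t(z')\,\mathrm dz'=0. \tag{2.9}$$
We often omit the index $t$.

**Lemma 2.4** | *Let $\sigma\in\{\ell,s\}$, and let $\kappa$ be $h^\sigma$ or $\sigma q^\sigma$. Then*
$$|\kappa|\lessapprox\sigma s+\sum_{b\le2s}b^{-1}\mathbf 1_{\{d_\sigma\le b\}},\qquad\|\kappa\|_{2,\infty}\lessapprox\sqrt\sigma,\qquad\|\kappa\|_{\rm op}\le C\sigma, \tag{2.10}$$
$$|\nabla_vh^\sigma|\lessapprox\sigma s+\sigma\sum_{b\le2s}b^{-2}\mathbf 1_{\{d_\sigma\le b\}}. \tag{2.11}$$
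*Moreover, uniformly in $z$,*
$$\int|\nabla_vh^s|\,g_t(z')\,\mathrm dz'\lessapprox s^2,\qquad\int\frac{|\nabla_vh^s|}{|x-x'|_\eta^2}\,g_t(z')\,\mathrm dz'\lessapprox1. \tag{2.12}$$

**Proof** Lemma 2.1 gives $\|K^{\rm near}*\varrho_t\|_{C^1}\le Cs$. Along the two trajectories, the values of $a$ differ by $\lessapprox|\xi|+(|\omega|\wedge1)$. Hence
$$|\kappa|\lessapprox\sigma s+\sum_{b\le2s}\kappa_b,\qquad\kappa_b=\int_0^\sigma\Big(\frac1b+\frac{|\omega|\wedge1}{b^2}\Big)\mathbf 1_{\{|\xi|\le b\}}\,\mathrm dr .$$
By (2.5), $\kappa_b\le Cb^{-1}\mathbf 1_{\{d_\sigma\le b\}}$. Since $\varrho$ is bounded, the $g_t$-integral of $\kappa_b$ in $z'$ is at most $C\sigma b$. Thus $\|\kappa_b\|_{2,\infty}^2\le C\sigma$. There are $O(\log N)$ values of $b$, so the first two bounds in (2.10) follow. The third follows from (2.8), as composition with the flow is an isometry from $L^2(g_{t+r})$ to $L^2(g_t)$.

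By the chain rule and (1.1),
$$|\nabla_vh^\sigma|\lessapprox\sigma s+\sum_{b\le2s}\int_0^\sigma\Big(\frac1{b^2}+\frac{r(|\omega|\wedge1)}{b^3}\Big)\mathbf 1_{\{|\xi|\le b\}}\,\mathrm dr . \tag{2.13}$$
The term indexed by $b$ is at most $C\sigma b^{-2}\mathbf 1_{\{d_\sigma\le b\}}$ by (2.5). Its $g_t$-integral is at most $C(\sigma b+\sigma^2)$. This proves (2.11) and the first bound in (2.12).

For the last bound, use
$$|x-x'|_\eta^{-2}\le1+C\sum_{b'\le2}(b')^{-2}\mathbf 1_{\{|\xi(0)|\le b'\}}.$$
On the set $\{|\xi(0)|\le b',|\xi(r)|\le b\}$, the integrand in (2.13) is at most $C(b\vee b')b^{-3}$ by (2.5). By (2.7), the measure of this set, integrated in $r$, is at most $C(b\wedge b')^3(b\vee b')$. Each pair $(b,b')$ therefore contributes at most
$$C\,\frac{(b\wedge b')^3(b\vee b')^2}{(b')^2b^3}\le C.$$
There are $O(\log^2N)$ pairs, and the constant terms contribute $\lessapprox1$. □

For a configuration $(z_i)$ and a set $G\subseteq[N]$, define
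$$\mathcal U_G[\kappa]=\frac1N\sum_{\substack{i,j\in G\\i<j}}\kappa(z_i,z_j),\qquad\mathcal T_G^\sigma=\frac1N\sum_{\substack{i,j\in G\\i\ne j}}R_i\cdot\nabla_vh^\sigma(z_i,z_j).$$
We drop the subscript when $G=[N]$. Put
$$Q=\Theta^{\rm far}+q^s,\qquad\mathcal W_G=\mathcal U[h^\ell]+\mathcal U_G[h^s-h^\ell],$$
$$\mathcal E_G=(\mathcal U-\mathcal U_G)[q^\ell-q^s]+(\mathcal T^\ell-\mathcal T^\ell_G)+\mathcal T^s_G .$$
Thus $\mathcal W_G$ uses the long window for pairs inside $G$ and the short window for all other pairs.

**Proposition 2.5** | *For fixed $G$, along any solution of (1) and for $t\le T$,*
$$\Big|\frac{\mathrm d}{\mathrm dt}(\mathcal L-\mathcal W_G)+\mathcal U[Q]+\mathcal E_G\Big|\lessapprox1 .$$

**Proof** By (2.4),
$$\dot{\mathcal L}+\mathcal U[\Theta^{\rm near}+\Theta^{\rm far}]=\sum_ia_t(Z_i)\cdot\Big(E_t-\frac{N-1}NK_N*\varrho_t\Big)(X_i).$$
The right-hand side has absolute value $\lessapprox1$ by Lemma 2.1. Next, write $h^\sigma_t$ as an integral over $t'=t+r\in[t,t+\sigma]$ and differentiate using (1.2). This gives
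$$\frac{\mathrm d}{\mathrm dt}\mathcal U_G[h^\sigma]=\mathcal U_G[q^\sigma-\Theta^{\rm near}]+\mathcal T_G^\sigma .$$
Hence $\dot{\mathcal W}_G=\mathcal U[q^s-\Theta^{\rm near}]+\mathcal E_G$. Subtracting proves the claim. □

## 3 UNIFORM REGULARITY ESTIMATES

In Sections 3 and 4, the time $t\le T$ is fixed and $z_1,\dots,z_N$ are i.i.d. with law $g_t$. An event is *overwhelming* if, for every fixed $M$, it fails with probability at most $e^{-MH}$ for large $N$, uniformly in $t$ and in any other parameters. An intersection of polynomially many such events is overwhelming. Unless stated otherwise, we apply Bernstein's inequality (A.1) with $p=HL$.

### 3.1 The emergence of regularity

For $y\in\mathbb R^6$, let
$$n_\sigma(y,b)=\#\{j\in[N]:d_\sigma(y,z_j)\le b\}.$$
This counts the particles whose mean-field trajectories meet a tube around that of $y$.

**Lemma 3.1** | *Fix $\sigma\in[0,2s]$. With overwhelming probability,*
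$$\sum_i\langle z_i\rangle\mathbf 1_{\{|z_i|>L\}}\le HL, \tag{3.2}$$
$$n_\sigma(y,b)\lessapprox Nb^2(b+\sigma\langle y\rangle)+H\qquad\text{for all }|y|\le N,\ b\in[\eta,1]. \tag{3.3}$$

**Proof** By Lemma 2.1, $\mathbb E\exp(c\langle z_1\rangle\mathbf 1_{\{|z_1|>L\}})\le1+1/N$ for small $c$. The exponential Markov inequality gives (3.2). For fixed $y$ and dyadic $b$, the bound (3.3) follows from (2.6) and (A.1). Take a union bound over dyadic $b\le4$ and a $c\eta$-net of $\{|y|\le N\}$. The Lipschitz property of $d_\sigma$ then covers all $y$ and $b$. □

The term $H$ in (3.3) allows for clusters. The next result removes it by deleting few particles. Its proof does not use the smoothed force $K_N$.

**Proposition 3.2** | *Fix $\sigma\in[0,2s]$ and $b\in[\eta,1]$, and put $\bar n=1+Nb^2(b+\sigma)$. With overwhelming probability, there is $G\subseteq[N]$ such that:*

*1) $|G^c|\lessapprox H$, and $|z_i|\le L$ for all $i\in G$;*

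*2) $\#\{j\in G:d_\sigma(y,z_j)\le b\}\lessapprox\bar n$ for all $|y|\le3L$;*

*3) $n_\sigma(z_i,b)\lessapprox\bar n$ for all $i\in G$.*

**Proof** **Step 1** Choose a $c\eta$-net of $\{|y|\le3L\}$ with at most $N^4$ points, and set $n=\lceil L^2\bar n\rceil$. Call a set of $n$ indices a *bundle* if there is a net point $y$ with $d_\sigma(y,z_j)\le2b$ for all its elements $j$.

By (2.6), a given index satisfies this condition for a given $y$ with probability at most $\pi=CL\bar n/N$. By independence, the probability that there are $\nu$ disjoint bundles is at most
$$\Big(N^4\binom Nn\pi^n\Big)^\nu\le\big(N^4(C/L)^n\big)^\nu\le e^{-n\nu}.$$
Take $\nu=\lceil HL/n\rceil$. With overwhelming probability, a maximal family of disjoint bundles then covers at most $HL$ indices.

Let $S$ consist of these indices and those with $|z_i|>L$. By (3.2), $\sum_{j\in S}\langle z_j\rangle\le3HL^2$. By maximality, each $|y|\le3L$ has fewer than $n$ indices $j\notin S$ with $d_\sigma(y,z_j)\le b$.

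**Step 2** For any set $A\subseteq[N]$, let $A'$ consist of those $i\notin A$ with $d_\sigma(z_i,z_j)\le b$ for at least $\bar n$ indices $j\in A$. Fix $A$ and condition on $(z_j)_{j\in A}$. Then $|A'|$ is binomial. By Markov's inequality and (2.6), its mean is at most
$$\frac{CN}{\bar n}\sum_{j\in A}b^2(b+\sigma\langle z_j\rangle)\le C\sum_{j\in A}\langle z_j\rangle .$$
Apply (A.1) with $p=HL^3$, and take a union bound over the at most $(N+1)^{3HL^2}$ sets $A$ with $|A|\le3HL^2$. This gives $|S'|\lessapprox H$ with overwhelming probability. The set $G=(S\cup S')^c$ has all three properties. □

**Corollary 3.3** | *Let $\deg_{\sigma,b}(i)=n_\sigma(z_i,b)-1$. For fixed $\sigma,b$ as above, the following hold with overwhelming probability:*
$$\sum_i\deg_{\sigma,b}(i)\lessapprox N^2b^2(b+\sigma)+H^2\qquad\text{if }Nb^2(b+\sigma)\le1, \tag{3.4}$$
$$\sum_i\deg_{0,b}(i)^2\lessapprox N^2b^3+N^3b^6+H^3. \tag{3.5}$$

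**Proof** Join $i\ne j$ when $d_\sigma(z_i,z_j)\le b$. By (2.6), each edge has probability at most $\pi=Cb^2(b+\sigma)$. The probability of $\nu$ disjoint edges is at most $(eN^2\pi/\nu)^\nu$. A maximal matching therefore has $\lessapprox N^2\pi+H$ vertices, and every edge meets one of them.

Take $G$ from Proposition 3.2. If $Nb^2(b+\sigma)\le1$, degrees are $\lessapprox1$ on $G$, and $\lessapprox H$ on $G^c$ by Lemma 3.1. This proves (3.4), and also (3.5) when $Nb^3\le1$. If $\sigma=0$ and $Nb^3>1$, degrees are $\lessapprox Nb^3$ on $G$ and $\lessapprox Nb^3+H$ on $G^c$. This proves the remaining case of (3.5). □

### 3.2 A uniform estimate for the force

To decouple sums over triples, we use a small family of subsets of $[N]$. Identify the indices with distinct points of $\mathbb F_2^n$, where $N\le2^n<2N$. Let $\mathcal J$ be the list of the zero sets in $[N]$ of all affine maps $\mathbb F_2^n\to\mathbb F_2$. It has at most $4N$ entries and contains $\emptyset$. Three distinct points of $\mathbb F_2^n$ are affinely independent. Thus, for $J$ uniform on $\mathcal J$, any three distinct indices belong to $J$ independently with probability $1/2$.

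Define
$$\tilde K(x,x')=K_N(x-x')-\frac N{N-1}E_t(x),\qquad R_i^J=\frac1N\sum_{m\notin J\cup\{i\}}\tilde K(x_i,x_m).$$
In particular, $R_i^\emptyset=R_i$.

**Lemma 3.4** | *With overwhelming probability, for all $J\in\mathcal J$ and $i\in[N]$,*
$$|R_i^J|\lessapprox H\lambda,\qquad|R_i^J|\lessapprox\lambda\,n_0(z_i,b_*),\qquad\sum_i|R_i^J|^2\lessapprox\eta^{-1}. \tag{3.6}$$

**Proof** Let $b\in\{\eta,b_*,N^{-1/4}\}$ and condition on $z_i$. The variables
$$K_N(x_i-x_m)\mathbf 1_{\{|x_i-x_m|>b\}}-\frac N{N-1}E_t(x_i),\qquad m\ne i,$$
are independent. By Lemma 2.1, they have mean $O(b)$, second moment $O(1/b)$ and size $O(1/b^2)$. Bernstein's inequality gives
$$|R_i^J|\lessapprox\frac1N\sum_{m\ne i}\frac{\mathbf 1_{\{|x_i-x_m|\le b\}}}{|x_i-x_m|_\eta^2}+b+\sqrt{\frac H{Nb}}+\frac H{Nb^2}.$$
For the first claim, take $b=\eta$ and use (3.3). For the second, take $b=b_*$ and use (2.2). For the third, take $b=N^{-1/4}$ and use (3.5) to get
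$$\begin{aligned}\sum_i|R_i^J|^2&\lessapprox\sum_{b'\le2b}\frac{N^2(b')^3+N^3(b')^6+H^3}{N^2(b')^4}+N^{1/2}+HN^{1/4}+H^2\\&\lessapprox\eta^{-1}+N^{1/2}+H^3\lambda^2.\end{aligned}$$
Finally, $H^3\lambda^2\le N^{17/35}\le N^{1/2}\le\eta^{-1}$. □

## 4 A REFINED ESTIMATE ON SPARSE SETS

Apply Proposition 3.2 with $(\sigma,b)=(2s,2b_*)$. Let $M_0\lessapprox H$ be the deterministic bound in its part 1), and let $D_0\lessapprox D$ bound the counts in parts 2) and 3). The following weaker property will persist over a time step.

**Definition 4.1** | A set $G\subseteq[N]$ is *sparse* for a configuration at time $t$ if:

1) $|G^c|\le M_0$, and $|z_i|\le2L$ for all $i\in G$;

2) $\#\{j\in G:d_s(y,z_j)\le b_*\}\le D_0$ for all $|y|\le2L$;

3) $n_s(z_i,b_*)\le D_0$ for all $i\in G$.

**Proposition 4.2** | *With overwhelming probability, simultaneously for all sparse sets $G$ and $G'$,*
$$|\mathcal W_G|\lessapprox Hs,\qquad|\mathcal E_G|\lessapprox HN^{-\varepsilon/2},\qquad|\mathcal W_G-\mathcal W_{G'}|\lessapprox\tau HN^{-\varepsilon/2}.$$

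**Proof** We work on the events of Lemma 3.1 for $\sigma\in\{\ell,s\}$ and of Lemma 3.4.

**Step 1 — Pairs meeting $G^c$.** Let $\kappa$ be $h^\sigma$ or $\sigma q^\sigma$, with $\sigma\in\{\ell,s\}$. Conditioning on $z_i$ and using (2.10) and (A.1), we obtain for every $i$ that
$$\Big|\frac1N\sum_{j\ne i}\kappa(z_i,z_j)\Big|\lessapprox\sqrt{H\sigma/N}+Hu\lessapprox Hu .$$
Sum over $i\in G^c$. Pairs inside $G^c$ are counted twice, and their total contribution is $\lessapprox H^2u$. Hence
$$|(\mathcal U-\mathcal U_G)[\kappa]|\lessapprox H^2u. \tag{4.1}$$
By (2.1), the first term of $\mathcal E_G$ has absolute value $\lessapprox H^2u/\ell=HN^{-\varepsilon}$.

Inequality (A.2) with $p=HL$ gives $|\mathcal U[h^s]|\lessapprox\sqrt{Hs}+Hs+H^2u$. Now $\mathcal W_G=\mathcal U[h^s]+(\mathcal U-\mathcal U_G)[h^\ell-h^s]$ and $H^2u\le1\le Hs$. So (4.1) proves the first claim.

By (2.11) and Lemma 3.1, for every $i$,
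$$\frac1N\sum_{j\ne i}\big(|\nabla_vh^\ell(z_i,z_j)|+|\nabla_vh^\ell(z_j,z_i)|\big)\lessapprox\ell s+\ell\sum_{b\le2s}\Big(b+\ell H+\frac H{Nb^2}\Big)\lessapprox H\lambda\ell .$$
Together with the first bound in (3.6), this yields
$$|\mathcal T^\ell-\mathcal T^\ell_G|\lessapprox H^3\lambda^2\ell=HN^{-4\varepsilon}.$$

**Step 2 — Triples.** For $J\in\mathcal J$ and any $G$ with $|G^c|\le M_0$, define
$$Y_{J,G}(z')=\frac1N\sum_{i\in G\setminus J}\Big(8R_i^J+\frac4N\tilde K(x_i,x')\Big)\cdot\nabla_vh^s(z_i,z').$$
Expand $R_i$ as a sum over $m\neq i$ in $\mathcal T^s_G$. If $m\ne j$, the event $\{j\in J,\ i\notin J,\ m\notin J\}$ has probability $1/8$. For $m=j$, the event $\{j\in J,\ i\notin J\}$ has probability $1/4$. Therefore
$$\mathcal T^s_G=\frac1{|\mathcal J|}\sum_{J\in\mathcal J}\ \sum_{j\in G\cap J}Y_{J,G}(z_j). \tag{4.2}$$

Put $Y=Y_{J,G}\mathbf 1_{\{|z'|\le2L\}}$. For fixed $J$ and $G$, this function depends only on $(z_m)_{m\notin J}$. Condition on those variables and apply (A.1) with $p=(M_0+H)L$. There are at most $4N(N+1)^{M_0}$ pairs $(J,G)$. Thus, with overwhelming probability, all of them satisfy
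$$\Big|\sum_{j\in G\cap J}Y(z_j)\Big|\lessapprox N\Big|\int Yg_t\Big|+\Big(HN\int Y^2g_t\Big)^{1/2}+H\|Y\|_\infty. \tag{4.3}$$

Now let $G$ be sparse. Then $Y(z_j)=Y_{J,G}(z_j)$ for $j\in G$. For $|z'|\le2L$, insert into (2.11) part 2) of Definition 4.1 when $b\le b_*$, and (3.3) when $b>b_*$. This gives
$$\frac1N\sum_{i\in G}|\nabla_vh^s(z_i,z')|\lessapprox s^2+sD\lambda+\frac{sH}{Nb_*^2}\lessapprox sD\lambda. \tag{4.4}$$

For $i\in G$, part 3) of Definition 4.1 and (3.6) give $|R_i^J|\lessapprox D\lambda$. Also $|\tilde K|/N\le C\lambda$. Hence
$$\|Y\|_\infty\lessapprox D^2\lambda^2s.$$
By Cauchy–Schwarz, (4.4), (2.12) and (3.6),
$$\begin{aligned}N\int Y^2g_t&\lessapprox sD\lambda\sum_i\int\Big(|R_i^J|^2+\frac\lambda N|\tilde K(x_i,x')|\Big)|\nabla_vh^s(z_i,z')|\,g_t(z')\,\mathrm dz'\\&\lessapprox sD\lambda\Big(\frac{s^2}\eta+\lambda\Big)\lessapprox\frac{D\lambda s^3}\eta .\end{aligned}$$

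The terms of $Y_{J,G}$ containing $R_i^J$ have mean zero by (2.9). The others have total mean of size $\lessapprox1/N$ by (2.12). Truncation changes the mean by at most $N^Ce^{-cL}$. So $N|\int Yg_t|\lessapprox1$.

Combining these bounds with (4.2), (4.3) and (2.2), we get $|\mathcal T_G^s|\lessapprox HN^{-\varepsilon/2}$. With Step 1, this proves the second claim.

**Step 3 — Changing the sparse set.** Fix $\sigma\in\{\ell,s\}$ and put $\hat h=h^\sigma\mathbf 1_{\{d_s>b_*\}}$. Since $d_\sigma\ge d_s$, (2.10) gives $|\hat h|\lessapprox1/b_*$. As $h^\sigma$ is canonical, (2.6) and (2.10) give for $|z|\le2L$ that
$$\Big|\int\hat h(z,z')g_t(z')\,\mathrm dz'\Big|\le\|h^\sigma\|_{2,\infty}\;g_t\{d_s(z,\cdot)\le b_*\}^{1/2}\lessapprox b_*s .$$
By (A.1), with overwhelming probability, every $i$ with $|z_i|\le2L$ satisfies
$$\Big|\frac1N\sum_{j\neq i}\hat h(z_i,z_j)\Big|\lessapprox b_*s+\sqrt{\frac{Hs}N}+\frac H{Nb_*}.$$

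Let $i\in G$, and let $c_j\in[0,1]$ equal $1$ for all but $2M_0$ indices. Inserting the weights $c_j$ changes the last sum by $\lessapprox H/(Nb_*)$. At most $D_0$ indices have $d_s(z_i,z_j)\le b_*$, and restoring them costs $\lessapprox Du$. By (2.3),
$$\Big|\frac1N\sum_{j\ne i}c_jh^\sigma(z_i,z_j)\Big|\lessapprox\tau N^{-\varepsilon/2}.$$

Take $c_j=1$ on $G\cap G'$, $c_j=1/2$ on $G\setminus G'$, and $c_j=0$ elsewhere. Summing over $i\in G\setminus G'$ gives
$$|(\mathcal U_G-\mathcal U_{G\cap G'})[h^\sigma]|\lessapprox\tau HN^{-\varepsilon/2}.$$
The same holds with $G$ and $G'$ exchanged. This proves the third claim. □

## 5 THE MEAN-FIELD LIMIT

### 5.1 Bounding the likelihood ratio

Let $\mathfrak h(t)=He^{\gamma t}$, with $\gamma>0$ to be fixed. By (2.8) and (2.10),
$$\|Q\|_{\rm op}\le C,\qquad\|Q\|_{2,\infty}\lessapprox s^{-1/2},\qquad\|Q\|_\infty\lessapprox(s\eta)^{-1}.$$
Apply (A.2) with $p=3\mathfrak h(t)$. By (2.1), both $\sqrt{H/s}$ and $H^2u/s$ are at most $HN^{-\varepsilon/4}$. Hence there is a constant $C_1$, independent of $\gamma$, such that for large $N$,
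$$|\mathcal U[Q]|\le C_1\mathfrak h(t) \tag{5.1}$$
outside a set of $g_t^{\otimes N}$-measure at most $6e^{-3\mathfrak h(t)}$. We fix $\gamma=2C_1$.

Let $\Omega_t$ be the intersection of (5.1) with the overwhelming events of Lemma 3.4, Proposition 4.2, Proposition 3.2 for $(2s,2b_*)$, and (3.4) for $(\tau,2\eta)$. The proofs define these events by finitely many Borel conditions on the time and the configuration, so they are jointly measurable. We have $g_t^{\otimes N}(\Omega_t^c)\le7e^{-3\mathfrak h(t)}$.

Call a time $t$ *good* if $Z(t)\in\Omega_t$, and put $t_n=n\tau$.

**Proposition 5.1** | *With probability at least $1-e^{-H}$:*

*1) $\mathcal L(t)\le\mathfrak h(t)$ for all $t\le T$;*

*2) every $t_n\le T$ is good, and the times in $[0,T]$ that are not good have measure at most $N^{-10}$.*

**Proof** **Step 1** Let $t^*=T\wedge\inf\{t:\mathcal L(t)\ge\mathfrak h(t)\}$. By Lemma 2.2,
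$$\mathbb P[t\le t^*,\ t\text{ is not good}]\le28e^{-2\mathfrak h(t)}\le28e^{-2H}.$$
Use a union bound for the grid times, and Fubini's theorem and Markov's inequality for the measure of the other times. With probability at least $1-CN^{10}e^{-2H}\ge1-e^{-H}$, part 2) then holds with $t^*$ in place of $T$. We work on this event.

For every configuration, $R_i$, $\dot{\mathcal L}$, $\mathcal U[Q]$ and $\mathcal E_G$ are bounded by $N^4$. The times that are not good thus contribute at most $N^{-6}$ to their integrals.

**Step 2** For $t_n\le t^*$, let $G_n$ be given by Proposition 3.2 for $Z(t_n)$, with parameters $(2s,2b_*)$. We claim that $G_n$ is sparse for $Z(t)$ whenever $t_n\le t\le t_{n+1}\wedge t^*$.

By (3.6), for every $i$,
$$\int_{t_n}^t|R_i|\lessapprox H\lambda\tau. \tag{5.2}$$
Let $t'\in[t,t+s]\subseteq[t_n,t_n+2s]$. By (1.1), (1.2) and (2.3),
$$\big|\Phi^x_{t,t'}(Z_i(t))-\Phi^x_{t_n,t'}(Z_i(t_n))\big|\le N^{o(1)}sH\lambda\tau\le b_*/2 .$$
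Consequently,
$$d^t_s(Z_i(t),Z_j(t))\le b_*\ \Longrightarrow\ d^{t_n}_{2s}(Z_i(t_n),Z_j(t_n))\le2b_*,$$
$$d^t_s(y,Z_j(t))\le b_*\ \Longrightarrow\ d^{t_n}_{2s}(\Phi_{t,t_n}y,Z_j(t_n))\le2b_* .$$
If $|y|\le2L$, then $|\Phi_{t,t_n}y|\le3L$. Finally, (1.2) and (5.2) give $|Z_i(t)|\le2L$ for $i\in G_n$. The claim follows.

**Step 3** Let $t\le t^*$ be good. Integrate Proposition 2.5 up to $t$, using $G_n$ on $[t_n,t_{n+1}]$. At each $t_n$ with $n\ge1$, both $G_{n-1}$ and $G_n$ are sparse. There are at most $T/\tau$ such changes. Proposition 4.2 and (5.1) therefore give
$$\mathcal L(t)\le C_1\int_0^t\mathfrak h+N^{o(1)}\big(1+Hs+HN^{-\varepsilon/2}\big)\le\tfrac12\mathfrak h(t)+o(H).$$
There is a good time $t\le t^*$ with $t^*-t\le2N^{-10}$. Since $|\dot{\mathcal L}|\le N^4$, we get $\mathcal L(t^*)<\mathfrak h(t^*)$. Thus $t^*=T$. □

### 5.2 Proof of Theorem 1.4

**Step 1** Volume preservation gives
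$$\operatorname{Ent}(F^N_t\,|\,g_t^{\otimes N})=\mathbb E[\mathcal L(t)]+N\operatorname{Ent}(f_0\,|\,g_0).$$
By Proposition 5.1, this is at most $\mathfrak h(T)+TN^4e^{-H}+\log4\le CH$. Then (A.3) gives
$$\|F^{N,k}_t-g_t^{\otimes k}\|_{L^1}\le C(kH/N)^{1/2}.$$
Since $\|g_t^{\otimes k}-f_t^{\otimes k}\|_{L^1}\le2k/N$, we obtain (1.3).

**Step 2** Work on the event of Proposition 5.1. By (1.2),
$$\sup_{t\le T}|Z_i(t)-\Phi_{0,t}(Z_i(0))|\le C\int_0^T|R_i|.$$
Cauchy–Schwarz and the last bound in (3.6) show that the left-hand side of (1.4) is $\lessapprox1/(N\eta)=N^{\beta-1}$.

**Step 3** For $t\in[t_n,t_{n+1}\wedge T]$, (1.1), (1.2) and (5.2) give
$$|X_i(t)-\Phi^x_{t_n,t}(Z_i(t_n))|\le N^{o(1)}H\lambda\tau^2\le\eta/2,$$
because $H\lambda\tau^2\le N^{-5/7}$. A pair that comes within distance $\eta$ in this interval thus satisfies $d^{t_n}_\tau(Z_i(t_n),Z_j(t_n))\le2\eta$. By (3.4), the number of such pairs is $\lessapprox N^2\eta^2\tau+H^2\lessapprox N^2\eta^2\tau$. Summing over $n$ proves (1.5). □

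## 6 EXAMPLES

**Extended charges** Let $\chi$ be a smooth radial probability density supported in $\{|x|\le1/2\}$, and put $\chi_\eta=\eta^{-3}\chi(\cdot/\eta)$. The force between two such charges is $K_N=K*\chi_\eta*\chi_\eta$. By Newton's theorem it equals $K$ for $|x|\ge\eta$, and the bounds in Assumption 1.1 follow by scaling. For $\beta>1/2$, estimate (1.5) says that a typical charge never overlaps another.

**Compactly supported data** The function $\exp(-1/(1-|z|^2))\mathbf 1_{\{|z|<1\}}$ satisfies the bounds in Assumption 1.2. These bounds are preserved by translations, dilations and finite positive combinations. The resulting probability densities are $L^1$-dense among all probability densities.

**Proof of Corollary 1.5** For either sign of $K$, every nonnegative $f_0\in C^1_c(\mathbb R^6)$ gives a global $C^1$ solution of (2) whose support is bounded on bounded time intervals [16, 17].

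Fix $\alpha\in(0,1)$. The spatial density is bounded in $C^1$, so Schauder estimates bound $E_t$ in $C^{1,\alpha}$. The flow has the same regularity. Since $f_0\in C^2_c$, the spatial density is then bounded in $C^{1,\alpha}$, and $E_t$ is bounded in $C^{2,\alpha}$. The map $t\mapsto E_t$ is continuous in the supremum norm, hence in $C_b^2$ by interpolation. Thus Assumption 1.3 holds.

The last assertion follows from (1.5), since $2-2\beta<1$. □

## 7 DISCUSSION AND CONCLUDING REMARKS

The closest results compare the particles directly with their mean-field trajectories. Lazarovici and Pickl [13] reached $\beta<1/3$, Graß [9] reached $\beta<7/18$, and Feistl-Held and Pickl [6] reached $\beta<5/12$. Their smoothness assumptions on $f_0$ are weaker than Assumption 1.2. Such a comparison is expected to stop at $\beta=1/2$, because over times of order one the trajectories fluctuate by about $N^{-1/2}$. We use mean-field trajectories only on short windows, and Lemma 2.2 lets us restart them.

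Without cutoff or noise, Hauray and Jabin [10] treated forces less singular than $|x|^{-1}$. Bresch, Duerinckx and Jabin [1] treated square-integrable forces, and Duerinckx and Jabin [3] the two-dimensional Coulomb force. Nam and Nguyen [15] cover the sub-Coulomb range in three dimensions, without a rate, and list the Coulomb case as open. For the exact three-dimensional force there are results for monokinetic data [18], for fluctuations around equilibrium [4], and with velocity noise [7].

Our argument resembles [2] in proving regularity uniformly in the smoothing and then using it against the irregular coefficient. The estimates of [2] need ellipticity and are not used. Several ingredients are borrowed:

- The comparison with a product measure comes from Yau's relative entropy method [19]. Jabin and Wang [11] used it for Vlasov systems with bounded forces, together with the cancellations of the kernel $\Theta$.
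- Short-time averaging of singular forces is central in [10], and the correctors are an instance of the perturbed test function method.
- Exceptional particles are treated separately in [6, 9].
- Proposition 3.2 combines the deletion method for upper tails [12] with the disjoint-family bound of Erdős and Tetali [5]. The family $\mathcal J$ is the standard three-wise independent family.

What is new here, to our knowledge, is the corrector whose window depends on a deleted set that is renewed along the trajectory.

### 7.1 Limitations

We do not claim that $18/35$ is sharp. It results from two constraints in our proof. Up to small powers of $N$, the sum over triples requires $H^4\ge\lambda^2/\eta$, while the deleted particles require $H^3\lambda^2u\le1$. Higher-order correctors might relax the first constraint. The second comes from our worst-case bound on close encounters among deleted particles, and removing the cutoff entirely would require a different treatment of these.

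## A BACKGROUND

**Bernstein's inequality** Let $Y_j$ be independent real random variables with $|Y_j|\le M$, and let $p\ge1$. With probability at least $1-2e^{-p}$,
$$\Big|\sum_j(Y_j-\mathbb EY_j)\Big|\le C\Big(\sqrt{p\sum\nolimits_j\mathbb EY_j^2}+pM\Big). \tag{A.1}$$
In particular, a sum of independent indicators with mean $\mu$ is at most $C(\mu+p)$ with that probability. For vectors, we apply (A.1) componentwise.

**Canonical U-statistics** Let $z_1,\dots,z_N$ be i.i.d., and let $\kappa$ be bounded, symmetric and canonical for their law. For $p\ge1$, with probability at least $1-6e^{-p}$,
$$|\mathcal U[\kappa]|\le C\Big(p^{1/2}\|\kappa\|_{L^2}+p\|\kappa\|_{\rm op}+\frac{p^{3/2}}{N^{1/2}}\|\kappa\|_{2,\infty}+\frac{p^2}N\|\kappa\|_\infty\Big),$$
with a universal constant $C$. This is the inequality of Giné, Latała and Zinn [8]; see [14] for the undecoupled form. For $p\le N^{1/2}$, it implies
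$$|\mathcal U[\kappa]|\le C\Big(p^{1/2}\|\kappa\|_{2,\infty}+p\|\kappa\|_{\rm op}+\frac{p^2}N\|\kappa\|_\infty\Big). \tag{A.2}$$

**Relative entropy** Write $\operatorname{Ent}(F\,|\,G)=\int F\log(F/G)$. Let $F^N$ be exchangeable, with marginals $F^{N,k}$. Superadditivity over $\lfloor N/k\rfloor$ blocks and Pinsker's inequality give
$$\|F^{N,k}-g^{\otimes k}\|_{L^1}^2\le\frac{4k}N\operatorname{Ent}(F^N\,|\,g^{\otimes N}). \tag{A.3}$$

## REFERENCES

[1] D. Bresch, M. Duerinckx and P.-E. Jabin. A duality method for mean-field limits with singular interactions. arXiv:2402.04695.

[2] R. A. Crowell. Existence for low-regularity McKean–Vlasov dynamics via emergence of regularity. arXiv preprint, August 2025.

[3] M. Duerinckx and P.-E. Jabin. A duality method for mean-field limits with singular interactions: The 2D Vlasov–Poisson equation and fluctuations. arXiv:2608.04104.

[4] M. Duerinckx and P.-E. Jabin. Singular mean-field limits for fluctuations around equilibrium. arXiv:2605.28979.

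[5] P. Erdős and P. Tetali. Representations of integers as the sum of $k$ terms. *Random Structures Algorithms* 1 (1990).

[6] M. Feistl-Held and P. Pickl. On the mean-field limit for the Vlasov–Poisson system. arXiv preprint, 2025.

[7] X. Feng and Z. Wang. Modulated Gibbs measure and mean-field limit for 3D Vlasov–Poisson–Fokker–Planck equations. arXiv:2609.08640.

[8] E. Giné, R. Latała and J. Zinn. Exponential and moment inequalities for U-statistics. In *High Dimensional Probability II*, Birkhäuser, 2000.

[9] P. Graß. *Microscopic derivation of Vlasov equations with singular potentials*. PhD thesis, LMU München; arXiv version, 2021.

[10] M. Hauray and P.-E. Jabin. Particle approximation of Vlasov equations with singular forces: propagation of chaos. *Ann. Sci. Éc. Norm. Supér.* 48 (2015).

[11] P.-E. Jabin and Z. Wang. Mean field limit and propagation of chaos for Vlasov systems with bounded forces. *J. Funct. Anal.* 271 (2016).

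[12] S. Janson and A. Ruciński. The deletion method for upper tail estimates. *Combinatorica* 24 (2004).

[13] D. Lazarovici and P. Pickl. A mean field limit for the Vlasov–Poisson system. *Arch. Ration. Mech. Anal.* 225 (2017).

[14] C. Houdré and P. Reynaud-Bouret. Exponential inequalities, with constants, for U-statistics of order two. In *Stochastic Inequalities and Applications*, Birkhäuser, 2003.

[15] P. T. Nam and T. T. Nguyen. Propagation of chaos with singular potentials: A weighted duality approach. arXiv:2611.25687.

[16] K. Pfaffelmoser. Global classical solutions of the Vlasov–Poisson system in three dimensions for general initial data. *J. Differential Equations* 95 (1992).

[17] J. Schaeffer. Global existence of smooth solutions to the Vlasov–Poisson system in three dimensions. *Comm. Partial Differential Equations* 16 (1991).

[18] S. Serfaty, with an appendix by M. Duerinckx and S. Serfaty. Mean field limit for Coulomb-type flows. *Duke Math. J.* 169 (2020).

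[19] H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg–Landau models. *Lett. Math. Phys.* 22 (1991).
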